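\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\To}{\longrightarrow}
\newcommand{\St}{\mathcal{S}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Subspaces and products of weak Asplund spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming Jensen's principle $\diamondsuit$, we construct a weak Asplund space with a closed subspace which is not weak Asplund, and a weak Asplund space whose product with a Hilbert space is not weak Asplund. All these spaces have density $\omega_1$, and we show that under Martin's Maximum there are no such examples of that density. In ZFC, we prove that $X\times E$ is weak Asplund for every weakly compactly generated space $E$ if and only if the dual ball of $X$ is in Stegall's class.
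\end{abstract}

\maketitle

A real Banach space is \emph{weak Asplund} if every continuous convex function on an open convex subset of it is G\^ateaux differentiable on a residual subset of its domain. Asplund \cite{Asplund} proved that weakly compactly generated spaces have this property, and it was later established for the weakly $\mathcal{K}$-analytic and the weakly countably determined spaces. The weak Asplund spaces are thus the class at the top of the hierarchy which grew out of weak compact generation \cite{Fabian}. At the bottom of this hierarchy the passage to subspaces is well understood. Rosenthal \cite{Rosenthal} showed that weak compact generation is not hereditary, and Avil\'es \cite{Aviles} determined how much the number of generating weakly compact sets can grow. At the top, two basic questions have long been open: must a closed subspace of a weak Asplund space be weak Asplund, and must a product of two weak Asplund spaces be weak Asplund? We refer to \cite{LarmanPhelps,Phelps,Fabian} for the background. Our main result, proved in Sections \ref{sectsplit}--\ref{sectexample}, is that neither statement is a theorem of ZFC.

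\begin{thm}\label{main}
Assume $\diamondsuit$. There are compact spaces $L$ and $\Omega$ of weight $\omega_1$ such that:
\begin{enumerate}
\item $C(L)\times C(\Omega)$ is weak Asplund, but it has a closed subspace which is not weak Asplund.
\item $C(L)$ is weak Asplund, but $C(L)\times\ell_2(\omega_1)$ is not.
\end{enumerate}
\end{thm}

The usual way to obtain weak Asplund spaces with good permanence properties is through the class of Stegall \cite{Stegall}, which is defined by means of usco maps. In \cite{Aviles}, $\mathcal{K}$-analyticity is graded according to the size of the domain of an usco, and it is useful to grade Stegall's class in the same way (see Section \ref{sectusco} for the terminology).

\begin{defn}
Let $\kappa$ be an infinite cardinal. A compact space $K$ belongs to $\St(\kappa)$ if every minimal usco from a Baire space of $\pi$-weight at most $\kappa$ into $K$ is single-valued on a residual set. It belongs to \emph{Stegall's class} if it belongs to $\St(\kappa)$ for all $\kappa$.
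\end{defn}

Dual balls always carry the weak$^*$ topology. Stegall's argument shows that $X$ is weak Asplund whenever $B_{X^*}\in\St(\dens X)$. Restrictions of this kind on the domain were exploited by Kalenda \cite{Kalenda2}. Building on \cite{Kalenda1,KMS}, and under hypotheses equiconsistent with a measurable cardinal, he found a weak Asplund space whose dual is not in Stegall's class. In Sections \ref{secttrees} and \ref{sectrelation} we prove, in ZFC, a converse to Stegall's argument. It identifies his class in terms of differentiability alone.

\begin{thm}\label{products}
Let $X$ be a Banach space and let $E$ be an infinite-dimensional weakly compactly generated space of density $\kappa\geq\dens X$. The following are equivalent:
\begin{enumerate}
\item $X\times E$ is weak Asplund.
\item $B_{X^*}\in\St(\kappa)$.
\end{enumerate}
Consequently, $B_{X^*}$ is in Stegall's class if and only if the product of $X$ with every Hilbert space is weak Asplund, if and only if the product of $X$ with every weakly compactly generated space is weak Asplund.
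\end{thm}

This contrasts with the theorem of Cheng and Fabian \cite{ChengFabian} that the larger class of G\^ateaux differentiability spaces is stable under products with separable spaces. For weak Asplund spaces, stability under products with the real line has been announced by Shang \cite{Shang}; we do not use that statement.

When $X$ has enough coordinates of its own, the factor $E$ is not needed.

\begin{thm}\label{positive}
Let $X$ be an infinite-dimensional Banach space. Suppose either that $X$ has a Markushevich basis, or that Martin's Maximum holds and $\dens X=\omega_1$. The following are equivalent:
\begin{enumerate}
\item $X$ is weak Asplund.
\item $B_{X^*}\in\St(\dens X)$.
\item Every closed subspace of every finite power of $X$ is weak Asplund.
\end{enumerate}
Under Martin's Maximum, the class of weak Asplund spaces of density at most $\omega_1$ is stable under closed subspaces and finite products.
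\end{thm}

Hence, provided that Martin's Maximum is consistent, both questions are undecidable for spaces of density $\omega_1$, and Theorem \ref{main} cannot be proved without an additional axiom. We do not know whether there are counterexamples of larger density in ZFC.

\section{Usco maps and Baire category}\label{sectusco}

Compact spaces are Hausdorff, and $B(x,r)$ is an open ball. A $\pi$-base of a space $Z$ is a family of nonempty open sets such that every nonempty open set contains one of them, and the $\pi$-weight is the least cardinality of a $\pi$-base. We need two classical facts on category, valid in any topological space \cite[8.29 and 8.33]{Kechris}.

The first is the Banach category theorem: for every nonmeager set $N$ there is a nonempty open set $U$ in which $N$ is \emph{everywhere nonmeager}, that is, $N\cap V$ is nonmeager for all nonempty open $V\subset U$. In particular, a set is residual if every nonempty open set contains a nonempty open set in which it is residual.

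The second concerns the Banach--Mazur game, in which two players alternately choose the terms of a decreasing sequence of nonempty open sets. If the second player has a strategy which forces the intersection to be contained in a set $R$, then $R$ is residual.

An \emph{usco} from $Z$ into $K$ is an upper semicontinuous map $\Phi$ whose values are nonempty compact subsets of $K$. We do not ask that the values cover $K$, and we write $\Phi(U)=\bigcup_{z\in U}\Phi(z)$. Every usco contains a minimal one. An usco is minimal if and only if it has the following property \cite[Section 3.1]{Fabian}:
\begin{itemize}
\item[(M)] If $U\subset Z$ and $G\subset K$ are open and $\Phi(U)\cap G\neq\emptyset$, then there is a nonempty open $V\subset U$ with $\Phi(V)\subset G$.
\end{itemize}

A continuous convex function $f$ on an open convex subset of a Banach space $X$ is locally Lipschitz, and its subdifferential $\partial f$ is a norm-to-weak$^*$ usco. The function is G\^ateaux differentiable at $x$ if and only if $\partial f(x)$ is a singleton, if and only if some selection of $\partial f$ is norm-to-weak$^*$ continuous at $x$ \cite[Sections 1 and 2]{Phelps}. Moreover:
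\begin{itemize}
\item[(D)] For each $y\in X$, the set of those $x$ for which $y$ is not constant on $\partial f(x)$ is meager.
\end{itemize}
Indeed, this is an $F_\sigma$ set which meets each line parallel to $y$ in a countable set.

The next proposition is due to Stegall. We include the argument because we have to keep track of $\kappa$.

\begin{prop}\label{stegall}
The class $\St(\kappa)$ contains the Eberlein compacta and is stable under closed subspaces, continuous images and finite products. If $B_{X^*}\in\St(\kappa)$ and $\dens X\leq\kappa$, then every closed subspace of $X$ is weak Asplund.
\end{prop}

Proof: Eberlein compacta are fragmentable, hence in Stegall's class \cite{Fabian}. Stability under closed subspaces is clear. Let $g:K\To K'$ be a continuous surjection and $\Phi$ a minimal usco into $K'$. Then $g^{-1}\circ\Phi$ contains a minimal usco $\Psi$, and $g\circ\Psi=\Phi$. This settles continuous images. By (M), the coordinates of a minimal usco into a product are minimal uscos, which settles products.

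The dual ball of a subspace of $X$ is a continuous image of $B_{X^*}$, so it only remains to show that $X$ is weak Asplund. It is enough to consider a convex $1$-Lipschitz function $f$ on an open ball. This ball is a Baire space of $\pi$-weight at most $\kappa$, so a minimal usco $\Phi\subset\partial f$ is single-valued on a residual set. At each point of that set every selection of $\Phi$ is continuous, and $f$ is G\^ateaux differentiable.\qed

\section{Biorthogonal systems and trees of open sets}\label{secttrees}

\begin{defn}
A \emph{null system} in $X$ is a biorthogonal system $(v_\gamma,v_\gamma^*)_{\gamma\in\Gamma}$ in $X\times X^*$ such that $\|v_\gamma\|\leq1$, $\sup_\gamma\|v_\gamma^*\|<\infty$, and $(v_\gamma^*(x))_{\gamma\in\Gamma}\in c_0(\Gamma)$ for every $x\in X$.
\end{defn}

\begin{thm}\label{coding}
If a weak Asplund space $X$ has a null system of infinite cardinality $\kappa$, then $B_{X^*}\in\St(\kappa)$.
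\end{thm}

Given a minimal usco, we shall translate its values by small combinations of the functionals $v_\gamma^*$, which record the moves of a Banach--Mazur game, and then take the support function of the resulting set. The link between this game and the generic behavior of a supremum is known in spaces of continuous functions, see \cite{KenderovRevalski}. There one can perturb by bump functions. The null system will replace them.

For the rest of this section we fix a null system indexed by a set $\Gamma$ of cardinality $\kappa$, with $\|v_\gamma^*\|\leq C$. We also fix a Baire space $Z$ with a $\pi$-base $\mathcal{B}$ of cardinality at most $\kappa$, a minimal usco $\Phi$ from $Z$ into $B_{X^*}$, and a nonempty open set $Z_0\subset Z$. It suffices to find a nonempty open subset of $Z_0$ in which $\Phi$ is single-valued on a residual set. Put
$$\eps_n=2^{-n^2},\qquad \eta_n=\eps_{n+2}/4,$$
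so that $\eps_{n+1}\leq2^{-n}\eps_n$ and $\sum_{k>n}\eps_k\leq2\eps_{n+1}$. Our trees consist of finite sequences ordered by extension. We denote by $|t|$ the length of $t$, and by $t|k$ its initial segment of length $k$.

\begin{lem}\label{tree}
There are a tree $T$, nonempty open sets $U_t\subset Z_0$ for $t\in T$, and pairwise different indices $\gamma(t)\in\Gamma$ for $t\neq\emptyset$, such that, writing $v_t=v_{\gamma(t)}$:
\begin{itemize}
\item[(T.1)] If $s\leq t$ then $U_t\subset U_s$. Each nonempty open subset of $U_s$ contains $U_t$ for infinitely many immediate successors $t$ of $s$.
\item[(T.2)] If $s\leq t$, $\emptyset\neq r\leq t$, $\phi\in\Phi(U_s)$ and $\phi'\in\Phi(U_t)$, then
$$\phi(v_r)\leq\phi'(v_r)+\eta_{|s|}.$$
\end{itemize}
\end{lem}

Proof: Consider the pairs $(U,\Lambda)$, where $U\subset Z_0$ is nonempty and open and $\Lambda\subset\Gamma$ has cardinality $\kappa$, ordered by inclusion in both coordinates. Let
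$$\rho(U,\Lambda)=\sup\{\phi(v_\gamma):\phi\in\Phi(U),\ \gamma\in\Lambda\}\in[-1,1].$$
Call $(U,\Lambda)$ \emph{$n$-stable} if $\rho(U',\Lambda')>\rho(U,\Lambda)-\eta_n/2$ for every pair $(U',\Lambda')$ below it. Below any pair there is an $n$-stable one: it is enough to take one at which $\rho$ is less than $\eta_n/2$ above its infimum over the pairs below the given one.

We attach to each node $s$ an $|s|$-stable pair $(U_s,\Lambda_s)$, beginning with any $0$-stable pair at the root. The immediate successors $t$ of $s$ correspond to the pairs $(V_t,i)$ with $V_t\in\mathcal{B}$, $V_t\subset U_s$ and $i<\omega$. There are at most $\kappa$ of them, so we can give them pairwise disjoint sets $\Lambda'_t\subset\Lambda_s$ of cardinality $\kappa$. By (M), there are $\gamma(t)\in\Lambda'_t$ and a nonempty open set $V_t'\subset V_t$ such that
\begin{equation}\label{nearmax}
\phi(v_t)>\rho(V_t,\Lambda'_t)-\eta_{|t|}/2\quad\text{for all }\phi\in\Phi(V'_t).
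\end{equation}
Using (M) again, we shrink $V'_t$ so that each $v_r$ with $\emptyset\neq r\leq t$ oscillates at most $\eta_{|t|}$ on $\Phi(V'_t)$. Then we take a $|t|$-stable pair $(U_t,\Lambda_t)$ below $(V'_t,\Lambda'_t\setminus\{\gamma(t)\})$.

The indices $\gamma(t)$ are pairwise different, and (T.1) holds. When $r\leq s$, (T.2) follows from the bound on the oscillation. When $s<r$, the pair $(V_r,\Lambda'_r)$ is below $(U_s,\Lambda_s)$, so (\ref{nearmax}) and stability give
$$\phi'(v_r)>\rho(U_s,\Lambda_s)-\eta_{|s|}/2-\eta_{|r|}/2\geq\phi(v_r)-\eta_{|s|}.$$
The last inequality holds because $\gamma(r)\in\Lambda_s$.\qed\\

We write $v_t^*=v^*_{\gamma(t)}$ and define
$$\psi_t=\sum_{\emptyset\neq r\leq t}\eps_{|r|}v_r^*,\qquad
F(x)=\sup\{(\phi+\psi_u)(x):u\in T,\ \phi\in\Phi(U_u)\}.$$
The function $F$ is sublinear and Lipschitz. Let $W_t$ be the set of those $x\in X$ for which this supremum, restricted to the nodes $u\geq t$, is strictly greater than the supremum restricted to all the other nodes. Both suprema are Lipschitz when $t\neq\emptyset$, so $W_t$ is open. We put $W_\emptyset=X$. Notice that
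\begin{equation}\label{firstlevel}
v_t\in W_t\quad\text{whenever }|t|=1.
\end{equation}
Indeed, $\psi_t(v_t)=\eps_1>\eta_0$ and $\psi_u(v_t)=0$ for $u\not\geq t$, so (T.2) with $s=\emptyset$ applies.

\begin{lem}\label{step}
Let $s\in T$, $x\in W_s$ and $\delta>0$. There is a nonempty open set $V\subset U_s$ such that:
\begin{enumerate}
\item $x$ oscillates at most $\delta$ on $\Phi(V)$.
\item For every nonempty open $V'\subset V$ there are $t'>s$ and $x'\in W_{t'}$ with $U_{t'}\subset V'$ and $\|x'-x\|\leq2\delta$.
\end{enumerate}
\end{lem}

Proof: Since the system is null, there is $n\geq|s|$ such that $|v_r^*(x)|\leq\delta/20$ whenever $|r|>n$. Let $\theta=\eps_{n+1}\delta/10$. As $x\in W_s$, we can find $u_0\geq s$ and $\phi_0\in\Phi(U_{u_0})$ with $(\phi_0+\psi_{u_0})(x)>F(x)-\theta$. Let $t=u_0|\min(n,|u_0|)$. Then $t\geq s$ and $|\psi_{u_0}(x)-\psi_t(x)|\leq\theta$. By (M), there is a nonempty open set $V\subset U_t$ which satisfies (1) and such that
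$$(\phi+\psi_t)(x)>F(x)-2\theta\quad\text{for all }\phi\in\Phi(V).$$

Let $V'\subset V$ be nonempty and open. Among the infinitely many immediate successors $t'$ of $t$ with $U_{t'}\subset V'$, choose one with $|v^*_{t'}(x)|\leq\theta$. Fix $\phi'\in\Phi(U_{t'})$. Then
\begin{equation}\label{almost}
(\phi'+\psi_{t'})(x)>F(x)-3\theta.
\end{equation}
Let $m=|t'|\leq n+1$. Put $\lambda_k=2^{-k}$ for $1\leq k<m$, $\lambda_m=1$, and
$$y=\sum_{k=1}^m\lambda_kv_{t'|k},\qquad x'=x+\delta y.$$
Since $\sum\lambda_k\leq2$, we have $\|x'-x\|\leq2\delta$.

To see that $x'\in W_{t'}$, take $u\not\geq t'$ and $\phi\in\Phi(U_u)$. Let $j<m$ be the length of the longest common initial segment of $u$ and $t'$. By (T.2), $\phi(y)\leq\phi'(y)+2\eta_j$. By biorthogonality,
$$\psi_{t'}(y)-\psi_u(y)=\sum_{k=j+1}^m\eps_k\lambda_k\geq g,\qquad\text{where }g=\eps_{j+1}\lambda_{j+1}.$$
If $j+1=m$, then $g=\eps_m$. If $j+1<m$, then $g\geq\eps_{j+2}\geq\eps_m$. In both cases $g\geq\eps_{j+2}=4\eta_j$ and $g\geq\eps_{n+1}$. Therefore
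$$(\phi'+\psi_{t'})(y)-(\phi+\psi_u)(y)\geq g-2\eta_j\geq\eps_{n+1}/2.$$
Together with (\ref{almost}), this yields
$$(\phi'+\psi_{t'})(x')-(\phi+\psi_u)(x')\geq-3\theta+5\theta=2\theta.$$
The bound does not depend on $u$ or $\phi$, so $x'\in W_{t'}$.\qed\\

Proof of Theorem \ref{coding}: There are dense open sets $O_i\subset X$, $i<\omega$, such that $F$ is G\^ateaux differentiable at every point of $\bigcap_iO_i$. We describe a strategy for the second player in the Banach--Mazur game on $U_\emptyset$.

The first move of the opponent contains some $U_{t_0}$ with $|t_0|=1$. By (\ref{firstlevel}), we can choose a closed ball $B_0\subset W_{t_0}\cap O_0$ of radius at most $1$. Suppose that the last move of the opponent contains $U_{t_i}$, and that we have a closed ball $B_i\subset W_{t_i}\cap O_i$, with center $x_i$ and radius $3\delta_i\leq2^{-i}$. We answer with the set $V_i$ given by Lemma \ref{step} for $t_i$, $x_i$ and $\delta_i$. By that lemma, the next move of the opponent contains some $U_{t_{i+1}}$, where $t_{i+1}>t_i$ and $W_{t_{i+1}}$ meets the interior of $B_i$. We choose a closed ball $B_{i+1}\subset B_i\cap W_{t_{i+1}}\cap O_{i+1}$ of radius at most $2^{-i-1}$, and continue.

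At the end of a play, let $x$ be the point of $\bigcap_iB_i$, and let $\psi$ be the norm limit of the functionals $\psi_{t_i}$. Suppose that $z\in\bigcap_iV_i$ and $\phi\in\Phi(z)$. Since $z\in U_{t_i}$ for all $i$, we have $\phi+\psi\leq F$ on $X$. On the other hand, $x\in W_{t_{i+1}}$, so $F(x)$ can be computed using only the nodes $u\geq t_{i+1}$. For these nodes $U_u\subset V_i$ and $\|\psi_u-\psi\|\leq4C\eps_{i+1}$. As $x$ oscillates at most $7\delta_i$ on $\Phi(V_i)$, we get
$$F(x)\leq(\phi+\psi)(x)+7\delta_i+4C\eps_{i+1}\|x\|$$
for every $i$. Hence $F(x)=(\phi+\psi)(x)$, and we have shown that $\Phi(z)+\psi\subset\partial F(x)$. But $x\in\bigcap_iO_i$, so $\Phi(z)$ is a singleton. Thus $\Phi$ is single-valued on a residual subset of $U_\emptyset$.\qed

\section{The relation between weak Asplund spaces and the classes $\St(\kappa)$}\label{sectrelation}

A Markushevich basis is a biorthogonal system whose vectors are linearly dense and whose functionals separate points. We use three known results.
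\begin{itemize}
\item[(a)] Weakly compactly generated spaces, and more generally weakly Lindel\"of determined spaces, have Markushevich bases \cite{HMVZ}.
\item[(b)] A space with a Markushevich basis has one with $\sup_\gamma\|v_\gamma\|\|v_\gamma^*\|<\infty$ \cite{HajekMontesinos}.
\item[(c)] Under Martin's Maximum, every Banach space of density $\omega_1$ has a quotient with a Schauder basis of length $\omega_1$ (Todor\v{c}evi\'c \cite{Todorcevic}).
\end{itemize}
A basis as in (b), once normalized, is a null system. Indeed, the coordinate map is a bounded operator into $\ell_\infty(\Gamma)$ which sends a dense subspace to finitely supported vectors. In infinite dimension, the cardinality of the basis is the density of the space.

In (c), normalize the basis and keep uncountably many indices for which the coordinate functionals are uniformly bounded. For the same reason, this is a null system in the quotient. Lifting the vectors and rescaling, we obtain a null system of cardinality $\omega_1$ in the original space.\\

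Proof of Theorem \ref{products}: We give $X\times E$ the sum norm, so that its dual ball is $B_{X^*}\times B_{E^*}$. By (a) and (b), $E$ has a null system of cardinality $\kappa$, and hence so does $X\times E$. If (1) holds, then $B_{X^*}\times B_{E^*}\in\St(\kappa)$ by Theorem \ref{coding}, and (2) follows. The converse follows from Proposition \ref{stegall}, because $B_{E^*}$ is an Eberlein compact.

If $B_{X^*}$ is in Stegall's class, that proposition applies to every weakly compactly generated $E$, whatever its density. Conversely, if all the products $X\times\ell_2(\kappa)$ are weak Asplund, then $B_{X^*}\in\St(\kappa)$ for all large $\kappa$, and hence for all $\kappa$.\qed\\

Proof of Theorem \ref{positive}: In both cases $X$ has a null system of cardinality $\dens X$, so (1) implies (2) by Theorem \ref{coding}. Proposition \ref{stegall} shows that (2) implies (3), and (3) contains (1). Under Martin's Maximum, every weak Asplund space of density at most $\omega_1$ therefore has its dual ball in $\St(\omega_1)$; in the separable case the ball is metrizable. The last assertion now follows from Proposition \ref{stegall}.\qed

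\section{Compact spaces with split points}\label{sectsplit}

From now on we assume $\diamondsuit$, and in particular the continuum hypothesis. We shall construct $L\notin\St(\omega_1)$, so that $C(L)\times c_0(\omega_1)$ is not weak Asplund. The problem is to embed this product in a weak Asplund space. By Theorem \ref{coding}, the larger space cannot have any uncountable null system, although it contains $c_0(\omega_1)$.

We obtain $L$ by splitting points of the Cantor set, and $\Omega$ by splitting points of $[0,\omega_1]$. Splitting the points of a small set of reals is the idea behind Kalenda's compacta \cite{Kalenda1}. Our splittings do not follow an order, and in this they resemble those of Koszmider \cite{Koszmider}. The preservation of closures along the construction is the method of the Kunen line \cite{JKR,Negrepontis}, and the use of guessing at limit ordinals goes back to Ostaszewski \cite{Ostaszewski}.

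Let $B$ be a compact space and let $(b_\xi)_{\xi\in I}$ be different points of $B$, where $I\subset\omega_1$. Denote by $\widehat B$ the set obtained by replacing each $b_\xi$ by two points $b_\xi^+$ and $b_\xi^-$, and by $\pi:\widehat B\To B$ the natural map. Given functions $g_\xi:\widehat B\To\{-1,0,1\}$, $\xi\in I$, the \emph{$\xi$-topology} is the topology generated by $\pi$ and the functions $g_\eta$ with $\eta<\xi$. The $\omega_1$-topology is called the \emph{final} topology.

\begin{lem}\label{compact}
Suppose that, for each $\xi\in I$:
\begin{enumerate}
\item $g_\xi(b_\xi^\pm)=\pm1$;
\item $g_\xi$ does not vanish over some neighborhood of $b_\xi$;
\item $g_\xi$ is continuous for the $\xi$-topology at every point which does not lie over $b_\xi$.
\end{enumerate}
Then the final topology is compact and Hausdorff, and $g_\xi(b_\eta^+)=g_\xi(b_\eta^-)$ whenever $\xi<\eta$.
\end{lem}

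Proof: The maps $\pi$ and $g_\xi$ separate points. Let $\mathcal{U}$ be an ultrafilter on $\widehat B$, and let $b=\lim_{\mathcal U}\pi$. If $b$ is not split, put $p=b$. If $b=b_\eta$, let $p$ be the point over $b$ with $g_\eta(p)=\lim_{\mathcal U}g_\eta$. We check by induction that $\lim_{\mathcal U}g_\xi=g_\xi(p)$ for all $\xi$. If $b_\xi=b$, this is the choice of $p$. Otherwise it follows from (3), since $\mathcal{U}$ converges to $p$ in the $\xi$-topology by the inductive hypothesis. So $\mathcal{U}$ converges to $p$. The last assertion also follows from (3) by induction on $\xi$.\qed\\

The functions $g_\xi$ will come from the next lemma. Let $Y$ be a topological space partitioned into clopen sets $C_n$, $n<\omega$. A family $\mathcal{F}\subset Y^k$ is \emph{deep} if, for every $n$, it contains a tuple with no entry in $C_0\cup\dots\cup C_n$. A function $g:Y\To\{-1,1\}$ \emph{splits} $\mathcal{F}$ if, for every $\sigma\in\{-1,1\}^k$, the family
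$$\{y\in\mathcal{F}:g(y_j)=\sigma_j\text{ for all }j\}$$
is deep. We allow $k=0$. In that case deep means nonempty, and a deep family is split by every function.

\begin{lem}\label{splitting}
Suppose that countably many deep families are given, and that in each of their tuples any two entries can be separated by a clopen set. Then there is a continuous $g:Y\To\{-1,1\}$ which splits all these families, is constantly $1$ on infinitely many $C_n$, and is constantly $-1$ on infinitely many $C_n$.
\end{lem}

Proof: List the pairs $(\mathcal{F},\sigma)$ so that each one occurs infinitely often. At each step $g$ has been defined on finitely many initial sets $C_n$. Take a tuple of $\mathcal{F}$ which avoids them, and extend $g$ continuously to finitely many further sets so that it takes the values $\sigma$ on this tuple. Then let $g$ be $1$ on the next set and $-1$ on the following one.\qed\\

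Let $\Delta=2^\omega$ with its usual measure. By the continuum hypothesis there is a Sierpi\'nski set $A=\{a_\xi:\xi<\omega_1\}\subset\Delta$, that is, an uncountable set which meets every null set in a countable set. We take the enumeration one-to-one. As a set, $L$ is $\Delta$ with the points $a_\xi$ split, and $\Omega$ is $[0,\omega_1]$ with the countable limit ordinals split. Both projections are denoted by $\pi$. The functions $g_\xi$ will be called $h_\xi$ in the case of $L$ and $w_\delta$ in the case of $\Omega$.

Let $P$ be the space of finite nonnegative atomless Borel measures on $\Delta$, with the weak$^*$ topology, and let $Q_n=P\times P\times\mathbb{R}^{n+1}$. This is a separable metrizable space, and we fix a countable base for it. A \emph{code} is a triple
$$(q,p,s)\in Q_{m+l}\times L^m\times\Omega^l,\qquad m,l<\omega,$$
in which neither $p$ nor $s$ has repeated entries. Codes will represent affine functions. The set $H$ of all codes has cardinality $\omega_1$, and it does not depend on the topologies that we are about to define.

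Transporting a $\diamondsuit$-sequence by a bijection from $\omega_1$ onto $H$, we obtain countable sets $D_\delta\subset H$, $\delta<\omega_1$, with the following property. Here $\chi$ is a sufficiently large regular cardinal.
\begin{itemize}
\item[($\diamondsuit$)] For every $\Sigma\subset H$ and any finitely many parameters in $H(\chi)$, there is a countable elementary submodel $M\prec H(\chi)$ containing $\Sigma$ and the parameters such that $D_\delta=\Sigma\cap M$, where $\delta=M\cap\omega_1$.
\end{itemize}
We call a limit ordinal $\delta$ \emph{good} if, for all $(q,p,s)\in D_\delta$, no entry of $p$ lies over a point $a_\xi$ with $\xi\geq\delta$. The ordinal $\delta$ in ($\diamondsuit$) is good as soon as the enumeration of $A$ is among the parameters.

Once $h_\eta$ is defined for all $\eta<\xi$, a \emph{$\xi$-basic} subset of $Q_n\times L^m$ is a product of a member of the fixed base of $Q_n$ and $m$ sets of the form
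$$\pi^{-1}(\Delta')\cap\bigcap_{\eta\in e}h_\eta^{-1}(\sigma_\eta),$$
where $\Delta'\subset\Delta$ is clopen, $e\subset\xi$ is finite and $\sigma_\eta=\pm1$. These sets form a countable base of a topology, which we again call the $\xi$-topology.

We now perform the recursion. At a limit stage $\delta$ we define first $w_\delta$ and then $h_\delta$. At any other stage $\xi$ we define only $h_\xi$.\\

\emph{Definition of $w_\delta$.} Let $Y=\pi^{-1}[0,\delta)\subset\Omega$ with the $\delta$-topology, whose clopen sets separate the points of $Y$. Take ordinals $\beta_n$ increasing to $\delta$, and put $C_0=\pi^{-1}[0,\beta_0]$ and $C_n=\pi^{-1}(\beta_{n-1},\beta_n]$. For $m,k<\omega$, a finite tuple $t$ in $\Omega$ and a $\delta$-basic set $V\subset Q_{m+|t|+k}\times L^m$, consider the family
\begin{equation}\label{familyw}
\{s\in Y^k:(q,p,t^\frown s)\in D_\delta\text{ for some }(q,p)\in V\}.
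\end{equation}
Only countably many of these families are nonempty. On $Y$, let $w_\delta$ be given by Lemma \ref{splitting} applied to those which are deep. Put $w_\delta(\delta^\pm)=\pm1$, and $w_\delta=0$ over $(\delta,\omega_1]$.

For $\sigma\in\{-1,1\}^k$ and $\beta<\delta$, let $E_\delta(m,t,\sigma,\beta)$ be the set of all $(q,p)\in Q_{m+|t|+k}\times L^m$ for which there is $s\in Y^k$ with
$$(q,p,t^\frown s)\in D_\delta,\qquad \pi(s_j)>\beta\ \text{ and }\ w_\delta(s_j)=\sigma_j\ \text{ for all }j.$$
These sets form a countable family $\mathcal{E}_\delta$.\\

\emph{Definition of $h_\xi$.} Let $Y=L\setminus\{a_\xi^+,a_\xi^-\}$ with the $\xi$-topology, and let $C_n=\pi^{-1}(\Delta_n)$, where
\begin{equation}\label{annuli}
\Delta_n=\{z\in\Delta: z|n=a_\xi|n,\ z(n)\neq a_\xi(n)\}.
\end{equation}
Take a good $\delta\leq\xi$, a set $E\in\mathcal{E}_\delta$ with $E\subset Q_n\times L^m$, a $\xi$-basic set $V\subset Q_n\times L^m$ and a set $J\subset\{1,\dots,m\}$. Consider the family
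\begin{equation}\label{familyh}
\{(p_i)_{i\in J}:(q,p)\in E\cap V\}.
\end{equation}
Since $\delta$ is good, the entries of each of these tuples lie in $Y$ and are separated by clopen sets of the $\xi$-topology. There are countably many such families. On $Y$, let $h_\xi$ be given by Lemma \ref{splitting} applied to those which are deep, and put $h_\xi(a_\xi^\pm)=\pm1$.\\

This completes the recursion. By Lemma \ref{compact}, $L$ and $\Omega$ with their final topologies are zero-dimensional compact spaces of weight $\omega_1$. For a limit ordinal $\delta$, the clopen sets
\begin{equation}\label{nbhd}
\{s\in\Omega:\beta<\pi(s)\leq\delta,\ w_\delta(s)=\pm1\},\qquad\beta<\delta,
\end{equation}
decrease to $\{\delta^\pm\}$, so they form a base at that point. Similarly, the sets $\pi^{-1}(\beta,\omega_1]$ form a base at $\omega_1$. Hence each continuous real function on $\Omega$ is constant on one of them.

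\begin{lem}\label{closure}
If $\delta$ is good and $E\in\mathcal{E}_\delta$, then the closure of $E$ in the $\delta$-topology equals its closure in the final topology.
\end{lem}

Proof: Let $(q,p)$ be in the closure of $E$ for the $\delta$-topology. We show by induction that it is in the closure for the $\xi$-topology whenever $\delta\leq\xi\leq\omega_1$. Limit steps are immediate, because a basic set involves only finitely many functions.

For the step from $\xi$ to $\xi+1$, let $J=\{i:\pi(p_i)=a_\xi\}$. If $i\notin J$, then $h_\xi$ is continuous at $p_i$ for the $\xi$-topology. Hence every neighborhood of $(q,p)$ in the $(\xi+1)$-topology contains a set
$$V'=\{(q',p')\in V:h_\xi(p'_i)=h_\xi(p_i)\text{ for all }i\in J\},$$
where $V$ is a $\xi$-basic neighborhood of $(q,p)$. By the inductive hypothesis, $E\cap V$ contains pairs $(q',p')$ with all the points $\pi(p'_i)$, $i\in J$, as close to $a_\xi$ as we wish. So the family (\ref{familyh}) is deep. It is therefore split by $h_\xi$, and $V'$ meets $E$.\qed

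\begin{lem}\label{notstegall}
$L\notin\St(\omega_1)$.
\end{lem}

Proof: Let $Z$ be $\Delta$ with the density topology. Its open sets are the measurable sets $U$ such that, for each $z\in U$, the relative measure of $U$ in the cylinder determined by $z|n$ tends to $1$. This topology is finer than the usual one, it is Baire, and its meager sets are exactly the null sets \cite[Chapter 22]{Oxtoby}. The sets $\{z\in F:F\text{ has density }1\text{ at }z\}$, with $F\subset\Delta$ compact of positive measure, form a $\pi$-base of cardinality $2^\omega=\omega_1$.

The map $z\mapsto\pi^{-1}(z)$ is an usco from $Z$ into $L$. Let $\Psi$ be a minimal usco contained in it, and fix $\xi$. The set $\Delta_n$ of (\ref{annuli}) has relative measure $1/2$ in the cylinder determined by $a_\xi|n$. So every neighborhood $U$ of $a_\xi$ in $Z$ meets $\Delta_n$ for all large $n$. The function $h_\xi$ is constantly $1$ over infinitely many $\Delta_n$ and constantly $-1$ over infinitely many others, so it takes both values on $\Psi(U)$. By upper semicontinuity, it takes both values on $\Psi(a_\xi)$. Thus $\Psi$ is single-valued at no point of $A$, and $A$ is not null.\qed

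\section{Suprema of affine functions}\label{sectsup}

Let $K$ be the disjoint union of $L$ and $\Omega$, and let $X=C(K)=C(L)\times C(\Omega)$. Functions on one of the two pieces are extended by zero to the other.

We first describe $X^*$. For $x\in X$, the set of those $\xi$ with $x(a_\xi^+)\neq x(a_\xi^-)$ is countable. This is true for the functions $h_\xi$ by Lemma \ref{compact}, and for the functions which factor through $\pi$. The general case follows from the Stone--Weierstrass theorem. Define $x^\circ$ on $\Delta$ by $x^\circ(a_\xi)=x(a_\xi^+)$, and $x^\circ(z)=x(z)$ for $z\notin A$. Since $\pi$ is a closed map, $x^\circ$ is continuous at each point over which $x$ is constant. So $x^\circ$ is bounded and has countably many discontinuities. By the portmanteau theorem, the map $\nu\mapsto\int x^\circ d\nu$ is continuous on $P$.

If $\lambda$ is an atomless Radon measure on $L$, its image $\nu$ on $\Delta$ is atomless. Moreover $\int x\,d\lambda=\int x^\circ d\nu$, because $x=x^\circ\circ\pi$ outside a countable subset of $L$. In particular $\lambda$ is determined by $\nu$. On the other hand, every Radon measure on $\Omega$ is purely atomic, since this is so on $[0,\omega_1]$ and the fibers of $\pi$ are finite.

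Let $(q,p,s)\in Q_{m+l}\times L^m\times\Omega^l$, not necessarily a code, and write $q=(\nu,\nu',c_0,\dots,c_m,d_1,\dots,d_l)$. We associate to it the continuous affine function
$$[q,p,s](x)=c_0+\int x^\circ d\nu-\int x^\circ d\nu'+\sum_{i=1}^mc_ix(p_i)+\sum_{j=1}^ld_jx(s_j).$$
The preceding remarks have two consequences:
\begin{itemize}
\item[(A.1)] For fixed $x$, the number $[q,p,s](x)$ depends continuously on $(q,p,s)$.
\item[(A.2)] Every continuous affine function on $X$ is a limit, uniformly on bounded sets, of functions associated to codes.
\end{itemize}

The following property of $X$ is the purpose of the construction.

\begin{thm}\label{countablesup}
Let $\mathcal{L}$ be a nonempty family of continuous affine functions on $X$ whose supremum $f$ is finite on a nonempty open set $O$. Then there are a ball $B\subset O$ and a countable family $\mathcal{L}_0\subset\mathcal{L}$ such that $f=\sup\mathcal{L}_0$ on $B$.
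\end{thm}

Proof: Fix a ball $B(x_0,2r)\subset O$. Let $\Sigma$ be the set of codes whose associated function is bounded above, on this ball, by some member of $\mathcal{L}$. By (A.2), and since the constant $c_0$ can be lowered, $f$ is the supremum on $B(x_0,2r)$ of the functions associated to $\Sigma$.

Take $M$ and $\delta$ as in ($\diamondsuit$), with $x_0$ and all the objects of the construction as parameters. Then $\delta$ is good and $D_\delta=\Sigma\cap M$. Put
$$B=B(x_0+rw_\delta,r/2)\subset B(x_0,2r).$$
We show that $f$ is the supremum on $B$ of the functions associated to $D_\delta$. This suffices, because we can then choose one member of $\mathcal{L}$ above each of them.

As $x_0\in M$, it has a constant value $c$ over $(\beta_0,\omega_1]$ for some $\beta_0<\delta$. Let $x\in B$. Then $x(\delta^+)>c+r/2$ and $x(\delta^-)<c-r/2$, while $|x-c|<r/2$ over $(\delta,\omega_1]$. Hence
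\begin{equation}\label{extreme}
x(\delta^-)\leq x(s)\leq x(\delta^+)\quad\text{for all }s\in\Omega\text{ with }\pi(s)\geq\delta.
\end{equation}

Consider a member of $\Sigma$. After permuting its entries in $\Omega$ together with their coefficients, we may write it as $(q,p,t^\frown s)$. Here $p\in L^m$, the entries of $t$ lie over $[0,\delta)\cup\{\omega_1\}$, and $s=(s_1,\dots,s_k)$ lies over $[\delta,\omega_1)$. Notice that $t\in M$. Let $\sigma_j=1$ if the coefficient of $s_j$ is nonnegative, and $\sigma_j=-1$ otherwise. Let $\bar s_j$ be $\delta^+$ in the first case and $\delta^-$ in the second. By (\ref{extreme}),
$$[q,p,t^\frown s](x)\leq[q,p,t^\frown\bar s](x)\quad\text{for all }x\in B.$$
By (A.1), it remains to prove that $(q,p,t^\frown\bar s)$ is in the closure of $D_\delta$.

Let $V$ be a $\delta$-basic neighborhood of $(q,p)$. It is defined from finitely many elements of $M$, so $V\in M$. For each $\beta<\delta$ there is a code $(q',p',t^\frown s')\in\Sigma$ with $(q',p')\in V$ and $\beta<\pi(s'_j)<\omega_1$ for all $j\leq k$, namely the given one. By elementarity there is such a code in $M$. That code belongs to $D_\delta$, and it satisfies $\pi(s'_j)<\delta$ for all $j$. Thus the family (\ref{familyw}) is deep, and so it is split by $w_\delta$. This means that $V$ meets $E_\delta(m,t,\sigma,\beta)$ for every $\beta<\delta$.

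As $V$ was arbitrary, $(q,p)$ is in the closure of each $E_\delta(m,t,\sigma,\beta)$ for the $\delta$-topology. By Lemma \ref{closure}, it is also in the closure for the final topology. Hence, for each final neighborhood $V'$ of $(q,p)$ and each $\beta<\delta$, there is $(q',p',t^\frown s')\in D_\delta$ with $(q',p')\in V'$, $\beta<\pi(s_j')<\delta$ and $w_\delta(s'_j)=\sigma_j$ for all $j$. In view of (\ref{nbhd}), this is what we had to prove.\qed

\section{A weak Asplund space with a subspace which is not weak Asplund}\label{sectexample}

\begin{thm}\label{isWA}
The space $X=C(K)$ is weak Asplund.
\end{thm}

Proof: Suppose that a continuous convex function $f$ fails to be G\^ateaux differentiable on a nonmeager set. This set is everywhere nonmeager in some ball on which $f$ is Lipschitz. On that ball, $f$ is the supremum of its supporting affine functions. By Theorem \ref{countablesup}, countably many of them suffice on a smaller ball $B_0$.

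The linear parts of these countably many functions are carried by $L\cup\Omega_0$, where $\Omega_0=\pi^{-1}([0,\beta]\cup\{\omega_1\})$ for some $\beta<\omega_1$. The set $\Omega_0$ is countable and compact. If $y\in X$ vanishes on $L\cup\Omega_0$, then $f$ is constant along the segments of $B_0$ parallel to $y$. Therefore all subgradients at points of $B_0$ are carried by $L\cup\Omega_0$.\\

\emph{Step 1: Nondifferentiability comes from atoms over $A$.} Choose countably many functions in $C(\Omega)$ whose restrictions are dense in $C(\Omega_0)$, and a countable dense subset of $\{g\circ\pi:g\in C(\Delta)\}$. Applying (D) to all of them, we obtain a nonmeager set $N_0\subset B_0$ such that, for each $x\in N_0$, there are different $\mu,\mu'\in\partial f(x)$ whose difference is carried by $L$ and has image zero on $\Delta$.

The atomic and atomless parts of $\mu-\mu'$ have atomic and atomless images respectively, so both images are zero. An atomless measure on $L$ is determined by its image. Hence
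$$\mu-\mu'=\sum_{\xi<\omega_1}c_\xi\,(\delta_{a_\xi^+}-\delta_{a_\xi^-}),\qquad 0<\sum_\xi|c_\xi|<\infty,$$
where $\delta_p$ is the Dirac measure at $p$. Let $\xi(x)$ be the least $\xi$ with $c_\xi\neq0$, and put $z_x=a_{\xi(x)}$. By Lemma \ref{compact},
$$(\mu-\mu')(h_{\xi(x)})=2c_{\xi(x)}\neq0.$$
So (D), applied to the functions $h_\xi$, shows that
\begin{equation}\label{meagerfibers}
\{x\in N_0:z_x=a\}\text{ is meager for every }a\in A.
\end{equation}

At least one of $\mu$ and $\mu'$ has an atom at $z_x^+$. We call it $\mu_x$. There are a rational number $\eps>0$ and a clopen neighborhood $\Delta'$ of $z_x$ in $\Delta$ such that
\begin{equation}\label{atom}
|\mu_x(\{z_x^+\})|>4\eps,\qquad|\mu_x|\big(\pi^{-1}(\Delta'\setminus\{z_x\})\big)<\eps.
\end{equation}
There are countably many pairs $(\eps,\Delta')$. So we can fix one such pair, a ball $B_1\subset B_0$, and a set $N_1\subset N_0\cap B_1$ which is everywhere nonmeager in $B_1$, in such a way that (\ref{atom}) holds for all $x\in N_1$.\\

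\emph{Step 2: Reduction to countably many atoms.} For $x\in N_1$, let $\ell_x(y)=f(x)+\mu_x(y-x)$. Since $N_1$ is dense in $B_1$ and the measures $\mu_x$ are uniformly bounded, $f=\sup_{x\in N_1}\ell_x$ on $B_1$. By Theorem \ref{countablesup}, there are a countable set $R\subset N_1$ and a ball $B_2\subset B_1$ such that
$$f=\sup_{x\in R}\ell_x\quad\text{on }B_2.$$

Take open sets $G_n\subset\Delta$ which contain $\{z_x:x\in R\}$ and whose intersection $G$ is null. As $A$ is a Sierpi\'nski set, $A\cap G$ is countable. By (\ref{meagerfibers}), the set $\{x\in N_1:z_x\in G\}$ is meager. Since $N_1\cap B_2$ is not meager, there are $n$ and a ball $B(u,2r)\subset B_2$ which is contained in the closure of
$$N_2=\{x\in N_1:z_x\notin G_n\}.$$

\emph{Step 3: The contradiction.} Choose $x\in R$ with $\ell_x(u)>f(u)-r\eps$. Let $U\subset\pi^{-1}(\Delta'\cap G_n)$ be a clopen subset of $L$ which contains $z_x^+$ but not $z_x^-$. By (\ref{atom}), $|\mu_x(U)|>3\eps$. Let $y$ be plus or minus the characteristic function of $U$, with the sign chosen so that $\mu_x(y)>3\eps$. Then
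\begin{equation}\label{large}
f(u+ry)\geq\ell_x(u)+r\mu_x(y)>f(u)+2r\eps.
\end{equation}

If $x'\in N_2$, then $U$ contains no point over $z_{x'}$, so $|\mu_{x'}(y)|<\eps$ by (\ref{atom}). Let $x'\in N_2$ tend to $u+ry$ in the inequality $f(u)\geq f(x')+\mu_{x'}(u-x')$. We obtain $f(u)\geq f(u+ry)-r\eps$, which contradicts (\ref{large}).\qed\\

Proof of Theorem \ref{main}: We have just seen that $X=C(L)\times C(\Omega)$ is weak Asplund. Quotients of weak Asplund spaces are weak Asplund \cite{Asplund}, so $C(L)$ is weak Asplund as well.

The space $L$ embeds in $B_{C(L)^*}$, so $B_{C(L)^*}\notin\St(\omega_1)$ by Lemma \ref{notstegall}. By Theorem \ref{products}, neither $C(L)\times\ell_2(\omega_1)$ nor $C(L)\times c_0(\omega_1)$ is weak Asplund. Finally, the successor ordinals are isolated points of $\Omega$, and their characteristic functions span a copy of $c_0(\omega_1)$ in $C(\Omega)$. Hence $C(L)\times c_0(\omega_1)$ is a closed subspace of $X$.\qed

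\section{Remarks on the examples}\label{sectremarks}

If we identify all the points of $\Omega$ which are not successor ordinals, we obtain the one-point compactification $\Omega'$ of a discrete set of cardinality $\omega_1$. The space $C(\Omega')$ is isomorphic to $c_0(\omega_1)$. Therefore, under $\diamondsuit$, the class of compact spaces $K$ for which $C(K)$ is weak Asplund is stable neither under continuous images nor under disjoint unions of two spaces.

Consider the indices of compact generation, $\mathcal{K}$-analyticity and $\mathcal{K}$-determinacy studied in \cite{Aviles}. If one of them is countable, the space is weakly countably determined, and all its closed subspaces are weak Asplund. For our space $X$ the three indices are thus equal to $\omega_1$, which is the least value that a counterexample to heredity can have. Large values are not by themselves an obstruction. Weakly Lindel\"of determined spaces can have arbitrarily large indices \cite[Theorem 2]{Aviles} and need not be weak Asplund \cite{ArgyrosMercourakis}, but by Theorem \ref{positive} the weak Asplund property is hereditary among them in ZFC.

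Theorem \ref{products}, applied to the space of \cite{Kalenda2}, shows that the product question has a negative answer in Kalenda's model as well. More generally, by Theorem \ref{products} and Proposition \ref{stegall}, the following two statements are equivalent in ZFC: products of two weak Asplund spaces are weak Asplund; the dual ball of every weak Asplund space is in Stegall's class. We do not know whether they are consistent. Nor do we know whether it is consistent that the weak Asplund property passes to closed subspaces in all densities.

\end{document}
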